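\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Homology spheres of minimal total absolute curvature]
{Homology spheres can have minimal total absolute curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Total absolute curvature, tight immersion, Morse number, homology sphere}
\subjclass[2020]{Primary 53C42; Secondary 57R70}

\begin{abstract}
For every $n\geq 200$ we construct a homology $n$-sphere, not simply connected,
that immerses in $\R^{n+1}$ with minimal total absolute curvature. We also show
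that every finitely presented group is the fundamental group of a hypersurface
of minimal total absolute curvature, and that in every dimension $n\geq 3$ there
is such a hypersurface which is tight over no field. Thus the two classical
definitions of tightness are inequivalent.
\end{abstract}

\maketitle

\section{Introduction}
The \textit{total absolute curvature} $\tau(f)$ of a smooth immersion
$f:M\to\R^N$ of a closed connected manifold is the mean number of critical
points of the height functions
\[
\ell_\eta:M\to\R,\quad \ell_\eta(x)=\eta\cdot f(x),\quad \eta\in S^{N-1}.
\]
Let $\gamma(M)$ be the \textit{Morse number} of $M$, the least number of
critical points of a Morse function, and let $\beta(M;\F)$ be the sum of the
Betti numbers over a field $\F$. Almost every $\ell_\eta$ is a Morse function, so
\begin{equation}\label{CL}
\tau(f)\geq\gamma(M)\geq\beta(M;\F).
\end{equation}
This goes back to Chern and Lashof~\cite{CL}, and Kuiper~\cite{Ku1} showed that
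$\gamma(M)$ is the infimum of $\tau$ over all immersions of $M$. One says that
$f$ has \textit{minimal total absolute curvature} if $\tau(f)=\gamma(M)$, and
that $f$ is \textit{tight} over $\F$ if $\tau(f)=\beta(M;\F)$. The word
``tight'' has been used for both conditions.

Kuiper developed the theory in~\cite{Ku2} under the hypothesis that
$\gamma(M)=\beta(M;\F)$ for some $\F$, which makes them equivalent;
see~\cite{CR},~\cite{BK} for accounts. The hypothesis holds for curves and
surfaces, and the standard manifolds violating it are the homology spheres that
are not simply connected. To our knowledge it has remained open whether the
infimum can be attained on such a sphere, or indeed on any manifold violating
the hypothesis. The evidence pointed against it, since a tight homology sphere
is a convex hypersurface~\cite{CL}, so that the infimum is not attained on an
exotic sphere. The closest positive result we know is due to Kuiper and
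Meeks~\cite{KM}, who found knotted surfaces that are not tight and minimize
$\tau$ in their isotopy classes. There the excess comes from the knotting, and
$\tau>\gamma$.

In this paper we show that the infimum can be attained.

\begin{theorem}\label{A}
For every $n\geq 200$ there are an integral homology $n$-sphere $M$ and a smooth
immersion $f:M\to\R^{n+1}$ with
\[
\tau(f)=\gamma(M)=130.
\]
The fundamental group of $M$ is the free product of four copies of the binary
icosahedral group.
\end{theorem}

If we do not insist on a homology sphere, then the fundamental group can be
prescribed and the dimension lowered. We write $\rank G$ for the least number of
generators of a group $G$.

\begin{theorem}\label{B}
For every finitely presented group $G$ and every $n\geq 5$ there is a closed
$n$-manifold $M$ with $\pi_1(M)\cong G$ that immerses in $\R^{n+1}$ with minimal
total absolute curvature. For every field $\F$,
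\[
\gamma(M)-\beta(M;\F)=4\,(\rank G-\dim H_1(G;\F)).
\]
\end{theorem}

\begin{theorem}\label{C}
For every $n\geq 3$ there are a closed $n$-manifold $M$ and a smooth immersion
$f:M\to\R^{n+1}$ such that $\tau(f)=\gamma(M)=10$, while $\beta(M;\F)=6$ for
every field $\F$.
\end{theorem}

We have not tried to optimize the bound $200$. We do not decide whether the
Poincar\'e $3$-sphere has an immersion of minimal total absolute curvature, nor
whether our immersions can be replaced by embeddings.

Our hypersurfaces are convex hypersurfaces with tunnels. Attaching a tunnel to
a flat part of a hypersurface is the classical way of making tight
examples~\cite{CR},~\cite{BK}; see Hebda~\cite{He} for higher dimensions and
K\"uhnel~\cite{Kue} for a polyhedral version. The cross-section of our tunnels
is a product of two convex hypersurfaces whose support functions depend affinely
on the position along the tunnel. This generalizes the familiar rotation
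construction (compare~\cite{Pi}). Along the tunnel, a height function is
critical on the cross-sections on four sheets and is affine on each, so the
tunnel adds a fixed number of critical points. This number does not depend on
the shapes of the convex bodies, nor on how the tunnels cross one another.

The shapes do affect the topology, because two convex curves in a plane can meet
any number of times. We use this freedom to make the mouths of the tunnels link
in a prescribed way. For Theorem~\ref{A} we arrange that the resulting handles
cancel in ordinary homology but survive in homology with local coefficients. The
manifold is then the boundary of an acyclic handlebody, the usual source of
homology spheres (see~\cite{Ke}), and none of its critical points can be spared.

\section{Preliminaries}

\subsection{The Morse inequalities}
Let $\phi$ be a Morse function on a closed connected orientable $n$-manifold
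$M$, with $c_k$ critical points of index $k$. For a linear representation $\rho$
of $\pi_1(M)$ over a field, the handle chain complex gives
\begin{equation}\label{morse}
c_k\dim\rho=\dim H_k(M;\rho)+\rank\partial_k+\rank\partial_{k+1}.
\end{equation}
The group $\pi_1(M)$ is generated by $c_1-c_0+1$ elements. With trivial
coefficients $\F$ we have $\rank\partial_1=c_0-1$, and hence
\begin{equation}\label{two}
\begin{aligned}
c_1&\geq\rank\pi_1(M),\\
c_2&\geq\rank\partial_2\geq\rank\pi_1(M)-\dim H_1(M;\F).
\end{aligned}
\end{equation}
Passing to $-\phi$ gives the same lower bound for $\rank\partial_{n-1}$.

\subsection{Affine families of convex bodies}
An \textit{oval} is a convex body whose boundary is smooth and positively
curved. If $h_K$ is the support function of an oval $K\subset\R^{p+1}$, then
\[
(r,\alpha)\mapsto\nabla h_K(\alpha)+r\alpha,\quad \alpha\in S^p,\quad |r|\ \text{small},
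\]
parametrizes a neighborhood of $\partial K$. We write $\|\cdot\|_K$ for the
gauge function of a convex body $K$ with $0$ in its interior.

A family of compact convex sets $K(z)$ is \textit{affine} if $h_{K(z)}(\alpha)$
is an affine function of $z$ for each $\alpha$. For example, $o(z)+r(z)P$ is
affine if $o$ and $r\geq 0$ are, and so is a product of intervals with affine
endpoints. An affine family over a compact set is uniformly approximated by
affine families of ovals: average the support functions against a smooth
approximate identity on the rotation group, and add a small ball.

\subsection{A handle with two critical points}

\begin{lemma}\label{handle}
Let $A\subset\R^k$, $k\geq 1$, be a convex body with smooth boundary, let
$k'\geq 2$, and let $\delta>0$. There is a smooth hypersurface
\[
H\subset A\times\{w\in\R^{k'}:|w|\leq\delta\},
\]
diffeomorphic to $A\times S^{k'-1}$ and equal to $\partial A\times\R^{k'}$ near
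its boundary $\partial A\times\{|w|=\delta\}$, on which the function
$\xi\cdot u+\zeta\cdot w$ has exactly two critical points whenever
$\zeta\neq 0$ and $\xi$ lies outside a fixed null set.
\end{lemma}

\begin{proof}
Assume $0\in\inte A$. Let $\Gamma$ be a smooth curve in the $(s,t)$-plane that
runs horizontally from $(0,\delta/3)$ to $(1/2,\delta/3)$, then turns with
positive curvature until it becomes vertical at $(1,2\delta/3)$, and then runs
vertically to $(1,\delta)$. Put
\[
H=\{(u,w):(\|u\|_A,|w|)\in\Gamma\}.
\]
For almost every $\xi\neq 0$ the function $\xi\cdot u$ has just two critical
points on $\partial A$, with values $h_+>0>h_-$. There are no critical points
over the horizontal part of $\Gamma$ since $\xi\neq0$, and none over the
vertical part since $\zeta\neq 0$. Over the curved part, the critical points
correspond to those of the four functions $h_+s\pm|\zeta|t$ and
$h_-s\pm|\zeta|t$ on $\Gamma$. Each of these has one critical point if its two
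coefficients have opposite signs, and none otherwise.
\end{proof}

Replacing $\partial A\times\{|w|\leq\delta\}$ by $H$ is a surgery along the
sphere $\partial A$.

\subsection{Nested tori}
Throughout, we let
\[
V_1=\R^{p+1},\quad V_2=\R^{q+1},\quad V=V_1\times V_2,\quad d=\dim V=p+q+2,
\]
where $p,q\geq1$. By a \textit{torus} we mean a product
$\partial K\times\partial L$, where $K\subset V_1$ and $L\subset V_2$ are ovals.
It has codimension $2$ in $V$. Let $\Sigma$ be the quotient of
$[0,1]\times S^p\times S^q$ obtained by collapsing both ends to a single point.
It has one cell in each of the dimensions $0,1,p+1,q+1,p+q+1$, and its cellular
boundary maps over $\Z$ vanish.

\begin{lemma}\label{nested}
Let $P\subset V_1$ and $Q\subset V_2$ be ovals with the origins in their
interiors. Let $0<r_1<\cdots<r_g$ and $0<s_1<\cdots<s_g$, and let $X$ be the
complement in $V$ of the tori $\partial(r_iP)\times\partial(s_iQ)$. Then $X$ is
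homotopy equivalent to a wedge of $g$ copies of $\Sigma$. The map
$(x,y)\mapsto(\|x\|_P,\|y\|_Q)$ from $X$ to the closed quadrant punctured at the
points $(r_i,s_i)$ is an isomorphism on fundamental groups.
\end{lemma}

\begin{proof}
Join the two axes by disjoint arcs, the $i$-th arc enclosing exactly the first
$i$ punctures. The punctured quadrant strongly deformation retracts onto the
union of the axes and the arcs. The retraction lifts to $X$, because it fixes
the axes. The preimage of the axes is the contractible set $V_1\cup V_2$.
Collapsing it turns the preimage of each arc into a copy of $\Sigma$.
\end{proof}

We call $\partial(r_iP)\times s_iQ$ the \textit{membrane} of the $i$-th torus.
It lies over the vertical slit from $(r_i,s_i)$ to the first axis. Thus
$\pi_1(X)$ is free on meridians of the tori, and the word of a loop is read off
from its crossings with the membranes.

\section{Surgery along tori and a first application}
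Let $D\subset\R^2$ be the closed unit disk and let $\Delta\subset\R^l$,
$l\geq0$, be a compact convex set. Suppose we are given the following data.

\vspace{2mm}

\noindent(i) Tori $T_i(z)=\partial K_i(z)\times\partial L_i(z)$,
$1\leq i\leq g$, defined by affine families of ovals over a neighborhood of
$\Delta$, and mutually disjoint for each $z$.

\vspace{2mm}

\noindent(ii) Affine maps $z_j:D\to\Delta$ and sets $C_j(u)\subset V$, for
$u\in D$ and $1\leq j\leq g'$. Either all $C_j(u)$ are points depending affinely
on $u$, or else $l\geq1$ and all are tori defined by affine families of ovals.
We let $C$ denote a point or $S^p\times S^q$ accordingly.

\vspace{2mm}

\noindent We assume that $C_j(u)$ misses every $T_i(z_j(u))$ for
$u\in\partial D$, and that the sets $\{z_j(u)\}\times C_j(u)$, $1\leq j\leq g'$,
are mutually disjoint for each $u\in\partial D$. Put
\[
Y=\{(z,v)\in\Delta\times V:v\notin\textstyle\bigcup_iT_i(z)\}.
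\]
By isotopy extension $Y$ is a trivial bundle over $\Delta$. The data (ii) define
maps $f_j:\partial D\times C\to Y$. Let $Z$ be obtained from $Y$ by attaching a
copy of $D\times C$ along each $f_j$.

\begin{proposition}\label{surgery}
Let $N=2+l+d$. There is a compact orientable $N$-manifold $W$, homotopy
equivalent to $Z$, whose boundary $M$ is connected, satisfies
$\pi_1(M)\cong\pi_1(W)$, and has an immersion $f:M\to\R^N$ with
\[
\tau(f)=\begin{cases}2+8g+2g'&\text{if the $C_j$ are points},\\
2+8g+8g'&\text{if the $C_j$ are tori}.\end{cases}
\]
Moreover, $W$ is obtained from a compact domain $W_0\subset\R^N$, homotopy
equivalent to $Y$, by attaching thickenings of the pieces $D\times C$.
\end{proposition}

\begin{proof}
Write the points of $\R^N$ as $(u,z,v)\in\R^2\times\R^l\times V$. Choose a smooth
convex function $\chi\geq0$ on $\R^l$ that vanishes near $\Delta$, with
$\{\chi\leq1\}$ compact and contained in the neighborhood in (i). Choose a
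proper smooth convex function $\chi'\geq0$ on $V$ that vanishes on a large ball
$V_0$ containing all the $T_i(z)$, $\chi(z)\leq1$, and all the $C_j(u)$ in its
interior. The convex bodies
\[
A=\{|u|^2+\chi(z)\leq1\},\qquad B=\{|u|^2+\chi(z)+\chi'(v)\leq1\}
\]
have smooth boundaries, and $\partial B\supset\partial A\times V_0$.

For each $i$ and for small $\delta$, consider the embedding
\begin{equation}\label{chart}
(u,z,r,s,\alpha,\alpha')\mapsto
\big(u,z,\nabla h_{K_i(z)}(\alpha)+r\alpha,\nabla h_{L_i(z)}(\alpha')+s\alpha'\big)
\end{equation}
of $A\times\{|(r,s)|\leq\delta\}\times S^p\times S^q$ into $B$. The preimage of
$\partial B$ is the part over $\partial A$. We replace this part of $\partial B$
by the image of $H\times S^p\times S^q$, where $H$ is given by
Lemma~\ref{handle} with $w=(r,s)$. The result bounds a domain $W_0$, namely $B$
with $g$ disjoint tunnels removed.

Next, suppose $C_j(u)$ is a torus. We use formula~\eqref{chart} with the two
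ovals defining $C_j(u)$, and with the coordinates $u\in D$ and
$w=(z-z_j(u),r,s)$. For small $\delta$, the image of
$\partial D\times\{|w|\leq\delta\}\times S^p\times S^q$ lies in the part of
$\partial B$ not yet altered, and these images are disjoint for different $j$.
We replace each by the image of $H\times S^p\times S^q$, where now
Lemma~\ref{handle} is applied to $D$. If $C_j(u)$ is a point, we do the same
with $w=(z-z_j(u),v-C_j(u))$ and without the sphere factors. The new pieces may
cross the earlier ones and each other. We obtain an immersion $f$ of
$M=\partial W$, where $W$ is the abstract manifold formed by attaching the
pieces $D\times\{|w|\leq\delta\}\times C$ to $W_0$.

We count the critical points of $\ell_\eta$, where $\eta=(\eta_0,\eta_1,\eta_2)$
with $\eta_1\in V_1$ and $\eta_2\in V_2$ nonzero. For almost every $\eta$ there
are two on $\partial B$. Neither lies in $\partial A\times V_0$, so neither has
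been removed. On a piece $H\times S^p\times S^q$ given by~\eqref{chart}, the
derivatives in $\alpha$ and $\alpha'$ vanish exactly when
$\alpha=\pm\eta_1/|\eta_1|$ and $\alpha'=\pm\eta_2/|\eta_2|$. By Euler's
identity, on each of these four copies of $H$ we have
\begin{equation}\label{key}
\ell_\eta=\eta_0\cdot(u,z)\pm|\eta_1|\big(h_{K_i(z)}(\alpha)+r\big)
\pm|\eta_2|\big(h_{L_i(z)}(\alpha')+s\big).
\end{equation}
This is an affine function of $(u,z,r,s)$. In the notation of
Lemma~\ref{handle}, its coefficient $\zeta$ is nonzero, and $\xi$ is a translate
of $\eta_0$ by a vector depending only on $\eta_1,\eta_2$. By Fubini's theorem
the piece carries exactly $8$ critical points for almost every $\eta$. The same
argument gives $8$ for each torus $C_j$ and $2$ for each point $C_j$. This
proves the formula for $\tau(f)$.

Finally, straightening the families $T_i(z)$ identifies $W_0$ with
$A\times X_0$, where $X_0$ is a closed ball in $V$ with open tubular
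neighborhoods of the $g$ tori removed. The projection to $(z,v)$ identifies the
homotopy type of $W_0$ with that of $Y$, and the attaching maps with the $f_j$.
So $W\simeq Z$. The pair $(A,\partial A)\times(X_0,\partial X_0)$ is
$2$-connected, as $\dim A\geq2$ and $X_0$ is connected. Hence $\partial W_0$ is
connected and $\pi_1(\partial W_0)\cong\pi_1(W_0)$. The remaining surgeries are
along submanifolds $\partial D\times C$ of codimension at least $3$ in
$\partial W_0$, so they have the same effect on the fundamental group as the
attachments of $D\times C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take a presentation of $G$ with $g=\rank G$ generators and relators
$w_1,\dots,w_{g'}$. Let $p=q=1$, $l=n-5$ and $\Delta=\{0\}$.

Choose an oval $P_0\subset\R^2$, with $0$ in its interior, that contains unit
disks $o_j+D$, $1\leq j\leq g'$, meeting $\partial P_0$ in disjoint closed arcs
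$J_j$ of positive length. For instance, let the radius of curvature of
$\partial P_0$ be a $\pi$-periodic function of the normal angle that is at least
$1$, and equals $1$ exactly on $2g'$ disjoint intervals.

Identify the generators with a basis of the fundamental group of the quadrant
punctured at $(1,1),\dots,(g,g)$. Let $\varphi_1,\varphi_2\geq0$ be smooth
functions on $\R^2\setminus\{0\}$, homogeneous of degree $0$ and supported in the
cones over the interiors of the $J_j$, such that $(\varphi_1,\varphi_2)$ maps
$J_j$ to a loop in the punctured quadrant representing $w_j$. For small
$\delta>0$ the functions
\[
N_k=(1+\delta\varphi_k)\|\cdot\|_{P_0},\quad k=1,2,
\]
are gauges of ovals. Put
\[
T_i=\{N_1=1+\delta i\}\times\{N_2=1+\delta i\},\qquad C_j(u)=(o_j+u,o_j+u).
\]
On $J_j$ we have $(N_1,N_2)=(1,1)+\delta(\varphi_1,\varphi_2)$. On the rest of
the circle $o_j+\partial D$ we have $N_1,N_2\leq1$ for small $\delta$, because
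$\|\cdot\|_{P_0}$ is bounded away from $1$ wherever $\varphi_1$ or $\varphi_2$ is
nonzero there. By Lemma~\ref{nested}, the loop $f_j$ represents $w_j$.

Proposition~\ref{surgery} now gives $M^n=\partial W$ with $\pi_1(M)\cong G$ and
$\tau(f)=2(1+4g+g')$. Up to homotopy, $W$ is a wedge of $g$ copies of $\Sigma$
with $g'$ two-cells attached. Writing $b=\dim H_1(G;\F)$, we get
\[
\beta(W;\F)=1+4g+g'-2(g-b).
\]
The maps $H_k(W)\to H_k(W,M)\cong H^{n+1-k}(W)$ all vanish. This is clear for
dimensional reasons unless $n=5$ and $k=3$. In that case $H_3(W)$ comes from the
domain $W_0\subset\R^6$, where all intersection numbers are zero. Hence
$\beta(M;\F)=2\beta(W;\F)$. By~\eqref{morse} and~\eqref{two}, applied to both
$\partial_2$ and $\partial_{n-1}$,
\[
\gamma(M)\geq\beta(M;\F)+4(g-b)=\tau(f).
\]
Equality follows from~\eqref{CL}.
\end{proof}

\section{The proof of Theorem~\ref{A}}
Each torus $T_i$ contributes cells of dimensions $1,p+1,q+1,p+q+1$ to $Y$, and
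each torus $C_j$ contributes four cells of one dimension higher to $Z$. We shall
pair off these cells, using eight tori of each kind. From now on
\[
p=47,\quad q=50,\quad d=99,\quad l=n-100.
\]

\subsection{Moves}
Let $K^-\subset\inte K^+$ be compact convex sets in $V_1$, and fix a
\textit{type}, which is either \textit{small} or \textit{large}. We say that a
compact convex set $K$ is
\begin{itemize}
\item \textit{outside} if $K\cap K^+=\emptyset$;
\item \textit{between} if $K\subset(\inte K^+)\setminus K^-$;
\item \textit{engaged} if $K\subset\inte K^+$ and, in addition,
$K\subset\inte K^-$ for the small type, or $K^-\subset\inte K$ for the large type.
\end{itemize}
We use the same words for $L\subset V_2$ relative to $L^-\subset\inte L^+$. So a
pair $(K,L)$ has one of four types, which we number by $\Z/4$:
\[
\begin{aligned}
0&=(\text{small},\text{small}),&\quad 1&=(\text{large},\text{small}),\\
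2&=(\text{small},\text{large}),&\quad 3&=(\text{large},\text{large}).
\end{aligned}
\]

\begin{definition}\label{moves}
A \textit{positive inner move} is a path $(K,L)$ made of four steps,
\[
\begin{aligned}
&(\text{between},\text{between})\to(\text{engaged},\text{between})
\to(\text{engaged},\text{engaged})\\
&\qquad\to(\text{between},\text{engaged})\to(\text{between},\text{between}),
\end{aligned}
\]
during which $K\subset\inte K^+$ and $L\subset\inte L^+$. In each step, the body
whose label does not change keeps that label throughout. A \textit{positive
outer move} is defined in the same way, with ``outside'' in place of
``engaged'', and with $K$ and $L$ remaining disjoint from $K^-$ and $L^-$. A
\textit{negative} move follows the list backwards. An inner move is
\textit{large} if its type is not $0$.
\end{definition}

We call $T^-=\partial K^-\times\partial L^-$ the inner torus and
$T^+=\partial K^+\times\partial L^+$ the outer torus. At each moment of a move
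one of the two bodies has a label, so $\partial K\times\partial L$ misses
$T^\pm$. Except during large inner moves, the whole of $K\times L$ misses
$T^\pm$. In an outer move, a point of $K\times L$ crosses the membrane of $T^+$
algebraically once and does not meet the membrane of $T^-$. In an inner move of
type $0$ the same holds with $T^+$ and $T^-$ interchanged.

\subsection{The choice of the tori}
The binary icosahedral group is
\[
I=\langle a,b\mid w_1,w_2\rangle,\qquad w_1=a^{-2}bab,\quad w_2=b^{-4}aba.
\]
It is perfect, and it embeds in $SU(2)$ with $a^3=b^5=-1$ and $a,b\neq-1$. In
this representation $\rho$ we therefore have
\begin{equation}\label{cyc}
\Phi_3(\rho(a)^{\pm1})=\Phi_5(\rho(b)^{\pm1})=0,\qquad
\Phi_k(t):=1-t+t^2-\cdots+t^{k-1}.
\end{equation}
Note that $\Phi_3(1)=\Phi_5(1)=1$.

The eight tori $T_i$ will form four concentric pairs $T_{m,1},T_{m,2}$, indexed
by $m\in\Z/4$. Their meridians will be called $a_m$ and $b_m$. Which member of a
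pair is the inner one will depend on $z$. The eight tori $C_j$ are indexed by
$j=(i,\epsilon)\in\Z/4\times\{1,2\}$. As $u$ goes round $\partial D$, the torus
$C_j(u)$ is to perform the following \textit{program} about the $m$-th pair,
with type $m-i$.

\vspace{2mm}

\noindent If $m=i$, then $T_{m,1}$ is the inner torus. The program spells
$w_\epsilon$, with an inner move for each $a^{\pm1}$ and an outer move for each
$b^{\pm1}$.

\vspace{2mm}

\noindent If $m\neq i$, then $T_{m,\epsilon}$ is the inner torus. Put $k=5$ if
$\epsilon=1$ and $k=3$ if $\epsilon=2$. The program consists of $k$ inner moves
of alternating signs, with a positive outer move between each two consecutive
ones, followed by $k-1$ negative outer moves.

\vspace{2mm}

For each $j$ the four programs have at most $7+3\cdot13=46$ moves in all. Given
$j$ and $m$, set $(R,S)=(2,4)$ if $T_{m,1}$ is the inner torus, and
$(R,S)=(4,2)$ otherwise.

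\begin{lemma}\label{realize}
There are numbers $t_m$, $m\in\Z/4$, differing pairwise by at least $10$, and
ovals $P\subset V_1$, $Q\subset V_2$ with the origins in their interiors and with
$|x_1|<5/4$ on $P$, having the following property. For each $j$ there are affine
families of ovals $K(u),L(u)$, $u\in D$, and for each $m$ there are affine maps
$o_m:D\to V_1$, $o'_m:D\to V_2$ and numbers $r,s\in(0,1]$, such that the first
coordinate of $o_m$ is $t_m$ and, relative to
\[
K^-=o_m+rP,\quad K^+=o_m+RP,\quad L^-=o'_m+sQ,\quad L^+=o'_m+SQ,
\]
{\rm(a)} the pair $(K(u),L(u))$ performs the $m$-th program as $u$ runs through
an arc of $\partial D$, the four arcs being disjoint;\\
{\rm(b)} at every $u\in\partial D$ not belonging to a move of the $m$-th program,
$K(u)$ is between or $L(u)$ is outside.
\end{lemma}

\begin{proof}
We first work with possibly degenerate boxes. We take
\[
P=[-1,1]^2\times[-\Lambda,1]^{p-1},\qquad Q=[-1,1]^2\times[-\Lambda,1]^{q-1},
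\]
where $\Lambda$ will be chosen large. We take $r=1$ if $K$ has small type, and
provisionally $r=0$ if it has large type, in which case ``engaged'' is to mean
$o_m\in K\subset\inte K^+$. Likewise for $s$. One box is contained in another if
this holds in every coordinate, and two boxes are disjoint if this holds in one
coordinate. So we may treat the coordinates separately.

\vspace{2mm}

\noindent\textit{The first two coordinates.} Choose four points
$u_m\in\partial D$ and a constant $\kappa$ such that the first coordinates $t_m$
of the points $\kappa u_m$ differ pairwise by at least $10$. In the first two
coordinates put
\[
\begin{aligned}
K(u)&=\kappa u+[-\tfrac13,\tfrac13]^2,&\quad o_m&=\kappa u_m,\\
L(u)&=20\kappa u+[-\tfrac13,\tfrac13]^2,&\quad o'_m&=20\kappa u_m.
\end{aligned}
\]
Call a coordinate interval \textit{neutral} if, after subtracting the
corresponding coordinate of $o_m$ or $o'_m$, it contains $0$ and lies in the
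interior of the corresponding side of $P$ or $Q$. A neutral interval prevents
neither ``between'' nor ``engaged'', for either type. Put
$\nu=\kappa\|u-u_m\|_\infty$. If $\nu\geq1/4$, then $L$ is outside. If
$\nu\leq1/3$, the first two intervals of $K$ are neutral, and if $\nu\leq1/60$,
so are those of $L$. We place the moves of the $m$-th program on disjoint
subarcs of the arc $\nu<1/60$.

\vspace{2mm}

\noindent\textit{Timing.} For each move choose four angles
$\theta_1<\theta_2<\theta_3<\theta_4$ in its subarc. The \textit{active arc} of
the body that changes its label first is $(\theta_1,\theta_3)$, and that of the
other body is $(\theta_2,\theta_4)$. We describe the remaining coordinates of
$K$. Those of $L$ are defined in the same way.

We assign one coordinate to each move, which is possible as $p-1=46$. In an
unassigned coordinate, $K$ and all the $o_m$ are $0$. In a coordinate assigned
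to the $m$-th program, we set $o_m=0$. For $m'\neq m$, we let that coordinate of
$o_{m'}(u)$ be the upper endpoint of the interval of $K(u)$. For large
$\Lambda$, this interval is then neutral relative to the pair $m'$.

For an open arc $J\subset\partial D$ with midpoint $u_J$ and length $2\omega$,
put
\[
\psi_J(u)=(u\cdot u_J-\cos\omega)/4.
\]
On $\partial D$ it is positive on $J$ and negative off $\overline J$. On $D$ we
have $|\psi_J|\leq1/2$.

\vspace{2mm}

\noindent\textit{Inner moves.} Remove from $\partial D$ the closed active arcs
of $K$ for the inner moves of the $m$-th program. There remain as many arcs $J$
as there are such moves. For each $J$ we use one coordinate, with the interval
\[
\{1+\psi_J(u)\}\quad\text{(small type)},\qquad[\psi_J(u),1]\quad\text{(large type)}.
\]
These intervals always lie in the interior of the side of $K^+$. For $u\in J$
the interval misses the side of $K^-$. For $u\notin\overline J$ it satisfies the
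condition for being engaged.

\vspace{2mm}

\noindent\textit{Outer moves.} Let $J$ be the active arc of $K$ for an outer
move, and let $u_0$ be the endpoint of $J$ that is $\theta_2$ or $\theta_3$. We
use the interval
\[
\begin{aligned}
&\{R+\kappa'\psi_J(u)\}&&\text{(small type)},\\
&[R+\psi_J(u)-\kappa'(1-u\cdot u_0),\ R+\psi_J(u)]&&\text{(large type)}.
\end{aligned}
\]
Choose $\kappa'$ so large that, on the active arcs of the inner moves of the
program, the first interval lies below $1$ and the second contains $0$. For
large $\Lambda$, the condition for being engaged then holds on those arcs, and
the interval lies in the interior of the side of $K^+$ for all
$u\notin\overline J$. The interval lies above $R$ for $u\in J$ near $u_0$, since
$\psi_J$ vanishes to first order at $u_0$ and $1-u\cdot u_0$ to second order.
These estimates are uniform as $\theta_2$ and $\theta_3$ approach a fixed point
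of $(\theta_1,\theta_4)$. So if $\theta_3-\theta_2$ is small, the first body is
outside on $[\theta_2,\theta_3)$ and the second is outside on
$(\theta_2,\theta_3]$.

\vspace{2mm}

Now fix one $\Lambda$ that is large enough for all $j$. Let each move begin just
before $\theta_1$ and end just after $\theta_4$. Divide it into steps at a point
just before $\theta_2$, a point of $(\theta_2,\theta_3)$, and a point just after
$\theta_3$. Then (a) holds. So does (b), because off the moves $K$ is between
for $\nu\leq1/3$, and $L$ is outside for $\nu\geq1/4$.

We have verified finitely many conditions, each on a compact arc. All are open
except the provisional conditions $o_m\in K$ and $o'_m\in L$. Add a small cube
centered at $0$ to $K$ and to $L$, and then replace the radii that were $0$ by
much smaller positive numbers. Now all the conditions hold in their proper form
and are open. We may therefore approximate $P$ and $Q$ by ovals, and $K(u)$ and
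$L(u)$ by affine families of ovals.
\end{proof}

Since $l\geq23$, we can choose eight injective affine maps $z_j:\R^2\to\R^l$
whose images are affinely independent. Let $\Delta$ be the convex hull of the
disks $z_j(D)$. Lemma~\ref{realize} prescribes centers and radii for the tori
$T_{m,\epsilon}$ on each of these disks. Extend them to affine functions on
$\R^l$, and put
\[
T_{m,\epsilon}(z)=\partial\big(o_m(z)+r_{m,\epsilon}(z)P\big)\times
\partial\big(o'_m(z)+s_{m,\epsilon}(z)Q\big).
\]
On each disk, and hence on $\Delta$, the radii lie in $(0,4]$, the first
coordinate of $o_m$ is $t_m$, and
\begin{equation}\label{radii}
r_{m,1}-s_{m,1}>r_{m,2}-s_{m,2}.
\end{equation}
The inequality follows from our choice of $(R,S)$, because $|r-s|<1$.
By~\eqref{radii} the two concentric tori of a pair never have the same radii, so
they are disjoint. Different pairs lie in the disjoint slabs $|x_1-t_m|<5$.
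These properties persist near $\Delta$.

Let $C_j(u)=\partial K(u)\times\partial L(u)$ be given by the lemma. By (a) and
(b), all the hypotheses of Proposition~\ref{surgery} hold. We obtain
$M^n=\partial W$ and an immersion $f:M\to\R^{n+1}$ with
\begin{equation}\label{130}
\tau(f)=2+8\cdot8+8\cdot8=130.
\end{equation}

\subsection{The topology of $W$}
Cut $Y$ along hyperplanes separating the slabs, and apply Lemma~\ref{nested} to
each part. We find that $Y$ is homotopy equivalent to a wedge of eight copies of
$\Sigma$, and that $\pi_1(Y)$ is free on meridians $a_m,b_m$ of
$T_{m,1},T_{m,2}$. We define $a_m,b_m$ by Lemma~\ref{nested} over the convex
part of $\Delta$ where both radii of $T_{m,1}$ are the smaller ones, orienting
them as the positive moves. Thus $W\simeq Z$ is a complex with one vertex, and
with eight cells in each of the dimensions
\begin{equation}\label{dims}
1,\ 2,\quad p+1,\ p+2,\quad q+1,\ q+2,\quad p+q+1,\ p+q+2.
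\end{equation}

Consider a large inner move, translating so that $K^\pm$ and $L^\pm$ do not
move. Put
\[
O=\inte(K^+\times L^+),\qquad
O_0=(\inte K^+\setminus K^-)\times(\inte L^+\setminus L^-).
\]
Let $O_1=O\setminus(K^-\times\partial L^-)$ if $K$ has large type, and
$O_1=O\setminus(\partial K^-\times L^-)$ otherwise. Both $O_0$ and $O_1$ are
simply connected, and $O_0\subset O_1$. The set $O_1$ misses all eight tori, and
$O_0$ misses all the membranes. Moreover,
\begin{equation}\label{O1}
\partial K\times\partial L\subset O_1\quad\text{throughout the move}.
\end{equation}
Indeed, suppose $K$ has large type. When $K$ has a label, $\partial K$ misses
$K^-$, and when $L$ has a label, $\partial L$ misses $\partial L^-$. The other
case is symmetric.

\begin{lemma}\label{group}
$\pi_1(W)$ is the free product $G$ of four copies of $I$.
\end{lemma}

\begin{proof}
Over $z_j(D)$, the complement of the eight membranes is simply connected, since
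each membrane is a disk bundle over a sphere of codimension at least $3$. So the
word of the loop traced by a point of $C_j(u)$ can be read from its crossings
with the membranes. By Lemma~\ref{realize}(b) these occur only during moves.
By~\eqref{O1}, the path traced in a large inner move can be deformed into $O_0$
with its ends fixed, so it contributes nothing. In a program of nonzero type the
outer moves cancel. Hence the relator given by $j=(i,\epsilon)$ is conjugate to
$w_\epsilon(a_i,b_i)$.
\end{proof}

Extend $\rho$ to $G$ by using it on each free factor. Let
\[
F_1=S^p\times\{*\},\quad F_2=\{*\}\times S^q,\quad F_3=S^p\times S^q
\]
be the cycles of positive dimension in $C$, and let $k_\iota=\dim F_\iota+1$.

At the two ends of a large inner move we have $K\times L\subset O_0$, so we may
shrink the torus to a point there. The move then maps the suspension of
$F_\iota$ into $O_1$ and defines a class in $H_{k_\iota}(O_1;\Z)$.

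\begin{lemma}\label{class}
This class is zero unless the move has type $\iota$. If the move has type
$\iota$, the class is $e$ or $-e$ according to the sign of the move, where $e$
does not depend on the move and maps to a generator of
$H_{k_\iota}(V\setminus T^-)\cong\Z$.
\end{lemma}

\begin{proof}
The map $H_k(O_1)\to H_k(O\setminus T^-)\cong H_k(V\setminus T^-)$ is Alexander
dual to the restriction in cohomology from $K^-\times\partial L^-$, or from
$\partial K^-\times L^-$, to $T^-$. It is therefore injective, and it suffices
to compute linking numbers. Fix $x_0\in\partial K^-$ and $y_0\in\partial L^-$.
The winding number of $\partial K$ about $x_0$ is $1$ if $K$ is engaged and of
large type. It is $0$ if $K$ is between, or engaged and of small type. The same
holds for $\partial L$ about $y_0$.

For $\iota=1$ we intersect with the disk $\{x_0\}\times L^-$. The cycle is swept
out by $\partial K(u)\times\{y(u)\}$, where $y(u)\in\partial L(u)$.
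Intersections occur only in the two steps in which $K$ changes its label. During
such a step, $y(u)$ lies in $\inte L^-$ if $L$ is engaged and of small type, and
off $L^-$ otherwise. In the former case the step contributes the change in the
winding number of $\partial K$ about $x_0$. So the total is $\pm1$ for type $1$
and $0$ for the other types. Its sign is determined by the sign of the move,
since $K$ disengages while $L$ is engaged in a positive move, and engages while
$L$ is engaged in a negative one. The case $\iota=2$ is symmetric.

For $\iota=3$ we intersect with the product of $\{x_0\}$ and a ray issuing from
$y_0$. A step in which $K$ changes its label contributes the change in the
winding number of $\partial K$ about $x_0$, multiplied by the winding number of
$\partial L$ about $y_0$. The total is $\pm1$ for type $3$, with its sign
determined as before, and $0$ for the other types.
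\end{proof}

\begin{proposition}\label{homology}
$W$ is acyclic over $\Z$. For each of the last six dimensions $k$
in~\eqref{dims}, we have $\dim H_k(W;\rho)=16$.
\end{proposition}

\begin{proof}
The four pairs of dimensions in~\eqref{dims} are not adjacent to one another.
The boundary map from degree $2$ to degree $1$ is an isomorphism over $\Z$,
because $I$ is perfect and its presentation is balanced. It remains to compute
the boundary of the $j$-th cell $D\times F_\iota$ in the universal cover of $Z$.
This is the class of a lift of $f_j|_{\partial D\times F_\iota}$ in
$H_{k_\iota}(\widehat Y)$, where $\widehat Y$ is the preimage of $Y$.

Away from the large inner moves, the convex set $K(u)\times L(u)$ misses all
eight tori. So we can deform $f_j$ by shrinking $C_j(u)$ to a point for those
$u$. The class in question then becomes the sum of the classes of the large
inner moves, each lifted to the copy of $O_1$ determined by the word preceding
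it. By Lemma~\ref{class}, only the program of type $\iota$ contributes. For
$j=(i,\epsilon)$ it is the program about the pair $m=i+\iota$. Its inner moves
alternate in sign and are separated by single positive outer moves. Therefore
\begin{equation}\label{boundary}
\partial(D\times F_\iota)=\pm\,g_0\,\Phi_k(g_1)\,\widetilde e.
\end{equation}
Here $\widetilde e$ is a lift of $e$, $g_0\in G$, and $g_1$ is a meridian of the
outer torus. Thus $g_1$ is conjugate to $b_m^{\pm1}$ when $k=5$, and to
$a_m^{\pm1}$ when $k=3$.

By~\eqref{cyc}, the right side of~\eqref{boundary} vanishes with coefficients in
$\rho$. As $\dim\rho=2$, this proves the second statement.

With integer coefficients the right side is $\pm e$. By Alexander duality,
$H_{k_\iota}(Y)$ is the direct sum of eight copies of $\Z$, one for each torus.
The class $e$ generates the summand of $T_{m,\epsilon}$. Its other components
vanish, because the convex set $O$ misses the other tori. Finally,
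$(i,\epsilon)\mapsto(i+\iota,\epsilon)$ is a bijection. So the boundary map is an
isomorphism over $\Z$.
\end{proof}

\subsection{The Morse number}
Since $W$ is acyclic, $M=\partial W$ is an integral homology sphere, and
$\pi_1(M)\cong G$ by Proposition~\ref{surgery}. The group $I$ has rank $2$.
Grushko's theorem, that rank is additive under free products~\cite{LS}, gives
$\rank G=8$.

Let $\phi$ be any Morse function on $M$. Then $c_0\geq1$, and~\eqref{two} gives
$c_1\geq8$ and $c_2\geq8$. For $k\leq99$ we have
\[
H_k(W,M;\rho)\cong H^{n+1-k}(W;\rho)=0,
\]
since $n+1-k>99$. So $H_k(M;\rho)\to H_k(W;\rho)$ is onto. By
Proposition~\ref{homology} and~\eqref{morse}, $c_k\geq8$ for each of the last
six dimensions in~\eqref{dims}. Thus $\phi$ has at least $65$ critical points of
index at most $99$. Applying this to $-\phi$, we find at least $65$ more, of
index at least $n-99>99$. Hence $\gamma(M)\geq130$. Together with~\eqref{130}
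and~\eqref{CL}, this proves Theorem~\ref{A}.\qed

\section{The proof of Theorem~\ref{C}}
Write $n=p+q+1$ with $p,q\geq1$, so that $\R^{n+1}=V_1\times V_2$. Fix unit
vectors $e_1\in V_1$ and $e_2\in V_2$, and let $\lambda_0=0$ and
$\lambda_1=4/5$. The four spheres
\[
P_i=S^n\cap\{y=\lambda_ie_2\},\qquad Q_i=S^n\cap\{x=\lambda_ie_1\},\qquad i=0,1,
\]
are mutually disjoint. The flat disks bounded by $P_i$ and $Q_j$ meet exactly
when $\lambda_i^2+\lambda_j^2<1$. So three of the pairs $(P_i,Q_j)$ have the same
linking number $\pm1$, and $(P_1,Q_1)$ has linking number $0$.

\vspace{2mm}

\noindent\textit{The immersion.} In the coordinates $(|x|,y)$, the spheres $P_0$
and $P_1$ are two points of the unit sphere of $\R\times V_2$. Alter this sphere
near the two points so that it remains smooth and convex and contains two small
flat disks. Join the disks by a thin handle along the chord between their
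centers. For this we use Lemma~\ref{handle} with $k=1$, shearing each half of
the handle along its axis to fit the corresponding disk. The shears preserve the
cylindrical middle part. By the proof of that lemma, almost every linear
function has one critical point on each half.

Now rotate by $O(p+1)$. On the rotated handle, the critical points of
$\eta_1\cdot x+\eta_2\cdot y$ are those of the two functions
$\pm|\eta_1||x|+\eta_2\cdot y$ on the original handle, so there are four. Do the
same for $Q_0$ and $Q_1$, using $O(q+1)$. The alterations of $S^n$ take place in
disjoint sets, so the altered sphere is convex. For almost every $\eta$ its two
critical points avoid the rotated flat disks. We obtain an immersion $f$ of a
closed orientable manifold $M$ with $\tau(f)=2+4+4=10$.

\vspace{2mm}

\noindent\textit{The homology.} Let $E$ be the complement in $S^n$ of open
tubular neighborhoods of the four spheres. Then $M$ is obtained from $E$ by
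identifying the boundary components around $P_0$ and $P_1$, and those around
$Q_0$ and $Q_1$. Each identification preserves the longitudes, which are orbits
of the rotation group, and reverses the meridians.

For $s,t\in\F^*$, let $\rho$ be the character that is trivial on $E$ and has
holonomy $s$ and $t$ across the two identified hypersurfaces. The
Mayer--Vietoris sequence computes $H_*(M;\rho)$ from a map
\[
\Theta:H_*(S^p\times S^q;\F)\oplus H_*(S^p\times S^q;\F)\to H_*(E;\F).
\]
On the first summand, $\Theta$ is the inclusion at $P_0$ minus $s$ times the
inclusion at $P_1$. On the second it is defined likewise with $Q_0,Q_1$ and $t$.
Both spaces have dimension $8$, so
\[
\dim H_*(M;\rho)=16-2\rank\Theta.
\]
The space $H_*(E)$ is spanned by a point, by the meridians $\mu_i$ of $P_i$ and
$\nu_i$ of $Q_i$, and by the four boundary components. The only relation is that
the boundary components add up to zero. Up to sign, the images under $\Theta$
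are
\[
\begin{array}{lll}
\text{points:}&1-s,&1-t,\\
\text{meridians:}&\mu_0+s\mu_1,&\nu_0+t\nu_1,\\
\text{longitudes:}&(1-s)\nu_0+\nu_1,&(1-t)\mu_0+\mu_1,\\
\text{top classes:}&[\partial_{P_0}]+s[\partial_{P_1}],&
[\partial_{Q_0}]+t[\partial_{Q_1}].
\end{array}
\]

For $s=t=1$, the first row has rank $0$, the two middle rows together have rank
$4$, and the last has rank $1$. Hence $\beta(M;\F)=6$ for every $\F$.

For $\F={\mathbb C}$ and $s=t=e^{i\pi/3}$ we have $(1-s)t=(1-t)s=1$, and the
three ranks are $1$, $2$ and $2$. So again $\dim H_*(M;\rho)=6$, but now
$H_0(M;\rho)=H_n(M;\rho)=0$. For any Morse function, both $\partial_1$ and
$\partial_n$ are therefore nonzero, and summing~\eqref{morse} gives
$\gamma(M)\geq6+4=10$. By~\eqref{CL} the proof is complete.\qed

\end{document}
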